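\documentclass[12pt]{extarticle}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\discr}{\mathrm{discr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Tr}{\mathrm{Tr}}

\title{\bf Counting Plane Curves by their Branch Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study affine plane curves that cover a line with $d$ sheets and $b$ branch points, with no bound on their degree. Every family of such curves has dimension at most $(\frac12+\frac1d)b+d-1$. Recovery from the branch points is unique outside a locus whose codimension grows linearly in $b$. For large $q$ prime to $d!$, we derive asymptotic formulas for the number of discriminants in $\FF_q[x]$ and for the number of monogenic extensions of $\FF_q(x)$. This proves, over these function fields, a conjecture of Bhargava, Shankar and Wang.
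\end{abstract}

\section{Introduction}

In 1878 Dedekind \cite{Ded} published a cubic number field whose ring of integers cannot be generated by one element. Fields that do have such a generator are called {\em monogenic}. For a cover of the affine line, the same condition says that the cover is the projection of a smooth plane curve. We determine how many covers are of this kind, and how often their branch points identify them.

Fix $d\geq3$ and a field $\kk$ whose characteristic is zero or larger than $d$. A {\em curve} will mean a polynomial in the normal form
\begin{equation}\label{eq:A}
A\,=\,z^d+A_2(x)\,z^{d-2}+A_3(x)\,z^{d-3}+\cdots+A_d(x),\qquad A_i\in\kk[x].
\end{equation}
It may be singular or reducible. Its branch points over the $x$-axis are the zeros of $B=\discr_z(A)$. We write $b=\deg B$. Two curves are {\em equivalent} if they differ by a scaling $A_i\mapsto t^iA_i$ with $t\in\kk^*$. The {\em inverse problem} for $B$ asks for all curves whose discriminant lies in $\kk^*B$.

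Agostini, Markwig, Nollau, Schleis, Sendra-Arranz and Sturmfels \cite{AMN} study this problem for projective curves of degree $d$, that is, under the hypothesis $\deg A_i\leq i$. They build on the plane Hurwitz numbers of Ongaro and Shapiro \cite{OS}, and they give algorithms for the $40$ cubics of Clebsch \cite{Cle} and the $120$ quartics of Vakil \cite{Vak}. The branch points, however, do not reveal the degree of a curve.

\begin{example}[$d=3$, $b=6$]\label{ex:birch}
The following polynomials are due to Birch \cite{BCHS}:
$$U=x^{10}+6x^7+15x^4+12x,\qquad V=x^{15}+9x^{12}+36x^9+72x^6+\tfrac{135}{2}x^3+\tfrac{27}{2}.$$
The curve $A=z^3-3Uz+2V$ has degree $15$. Its discriminant is
$$108\,(U^3-V^2)\,=\,-729\,(3x^6+14x^3+27).$$
So $A$ has six simple branch points, just like a cubic. Cancellation has removed $24$ of the expected $30$.
\hfill$\diamond$
\end{example}

Such cancellation is the obstacle to counting by discriminant. Our results show that it is rare, for every $d$. They involve the two numbers
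$$w\,=\,d(d-1)\qquad\text{and}\qquad\gamma\,=\,\frac12+\frac1d .$$
Every family of curves with $b$ branch points has dimension at most $\gamma b+d-1$. The polynomials $B$ with two inequivalent solutions lie in a variety of dimension at most $(\gamma-\epsilon)b$, where $\epsilon=\epsilon(d)>0$ and $b$ is large. Finally, let $q$ be prime to $d!$ and large in terms of $d$. Then the number of monogenic extensions of $\FF_q(x)$ of degree $d$, with discriminant of degree $b$, equals
\begin{equation}\label{eq:main}
\frac{\theta(b)}{q}\,q^{\gamma b}\,+\,O\bigl(q^{(\gamma-\epsilon/2)b}\bigr)\qquad\text{as }b\to\infty .
\end{equation}
Here $\theta(b)>0$ is a volume that depends on $b$ only modulo $w$.

The exponent $\gamma$ comes from number theory. Bhargava, Shankar and Wang \cite[Corollary 1.3]{BSW} construct $\gg X^{\gamma}$ monogenic number fields of degree $d$ and discriminant below $X$, and they conjecture that this exponent is optimal. Formula (\ref{eq:main}) proves the analogue over $\FF_q(x)$, with $X=q^b$, in asymptotic form. The sieves in \cite{BSW} and in Poonen's work \cite{Poo} order polynomials by the size of their coefficients, so they give lower bounds only. We know of no earlier upper bound of the conjectured order for any $d\geq4$, over $\mathbb Z$ or over $\FF_q[x]$. For the cubic case over $\mathbb Z$ see \cite{ABS,CK}. Lower bounds for the number of distinct discriminants over $\mathbb Z$ appear in \cite{DOS}. Polynomials with one prescribed discriminant are the subject of Gy\H{o}ry's theory \cite{EG}, which is extended to positive characteristic in \cite{BN,Shl}.

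We proceed in three steps. Section \ref{sec2} proves the dimension bound, stated in Theorem~\ref{thm:dim}. As in Zariski's treatment of Severi varieties \cite{Zar}, we estimate first order deformations. Cancellation at infinity is controlled by a spanning tree on the $d$ sheets.

Section \ref{sec3} is about recovery. Its main result is Theorem \ref{thm:rec}. In the spirit of the variational Torelli theorem \cite{Don}, we read off a curve from the ways in which its branch points can move. We show that partial knowledge of these motions is enough.

Section \ref{sec4} turns dimensions into point counts. Theorem \ref{thm:count} contains (\ref{eq:main}), together with an asymptotic formula for the number of $B$ whose inverse problem is solvable. As in \cite{EVW}, we need $q$ large in order to absorb factors of the form $C^b$. We make no claim for small $q$ or for number fields.

\section{Dimensions and Spanning Trees}\label{sec2}

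In this section and the next, $\kk$ is algebraically closed. The {\em height} of a curve is $\kappa=\max_i\,(\deg A_i)/i$. Curves of height at most $k$ form an affine space $\cP_k$. Since $2+3+\cdots+d=\gamma w$, we have $\dim\cP_k=\gamma wk+d-1$ for integers $k\geq0$. The {\em defect} of a curve with $B\neq0$ is
$$h\,=\,w\kappa-b .$$
Example \ref{ex:birch} has height $5$ and defect $24$.

\begin{theorem}\label{thm:dim}
Let $Z$ be an irreducible subvariety of some $\cP_k$. Suppose that its general member has defect $h$ and a nonzero discriminant of degree $b$. Then
\begin{equation}\label{eq:dim}
\dim Z\,\leq\,\gamma b+d-1-\frac{\min(h,b)}{w}.
\end{equation}
If the Galois group of the generic member over $\kk(Z)(x)$ is not the symmetric group $\mathbb S_d$, then $\dim Z\leq b/2+d-1$.
\end{theorem}

The bound does not involve $k$, and it is sharp. Since $h\geq0$ by (\ref{eq:h}) below, it singles out the curves studied in \cite{AMN} when $b=d(d-1)$.

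\begin{corollary}
Let $b=wk$ for a positive integer $k$. Among all closed irreducible families of curves with $b$ branch points, $\cP_k$ is the only one of maximal dimension.
\end{corollary}

We prepare the proof with two lemmas. Let $z_1,\ldots,z_d$ be the roots of $A$ in a splitting field $L$, and extend the valuation $-\deg$ to $L$. For each edge $e=ij$ of the complete graph on $\{1,\ldots,d\}$, with $i<j$, we set
$$z_e=z_i-z_j\qquad\text{and}\qquad\lambda_e=\deg z_e .$$
We write $\sqrt B=\prod_ez_e$. The Newton polygon shows that $\kappa=\max_i\deg z_i$. The roots sum to zero, so $dz_i=\sum_j(z_i-z_j)$. Therefore
\begin{equation}\label{eq:h}
\kappa\,=\,\max_e\lambda_e\,=\,\max_{j>1}\lambda_{1j}\qquad\text{and}\qquad h\,=\,2\sum_e(\kappa-\lambda_e).
\end{equation}

\begin{lemma}\label{lem:tree}
Some spanning tree $\Gamma$ satisfies $\,\sum_{e\in\Gamma}\lambda_e\leq b/d-h/w$.
\end{lemma}

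\begin{proof}
Let $\Gamma$ be a spanning tree of minimal weight for $\lambda$, and fix $t<\kappa$. By the ultrametric inequality, the edges with $\lambda_e\leq t$ form disjoint cliques. Their sizes $m_1,m_2,\ldots$ are at most $d-1$. The number of these edges is $\frac12\sum m_i(m_i-1)$, and exactly $\sum(m_i-1)$ of them lie in $\Gamma$. We integrate the inequality $\sum m_i(m_i-1)\leq(d-1)\sum(m_i-1)$ over $t<\kappa$. This gives $h\leq(d-1)\sum_{e\in\Gamma}(\kappa-\lambda_e)$. Hence
$$\sum_{e\in\Gamma}\lambda_e\,\leq\,(d-1)\kappa-\frac h{d-1}\,=\,\frac{b+h}d-\frac h{d-1}\,=\,\frac bd-\frac hw .\qedhere$$
\end{proof}

\begin{lemma}\label{lem:local}
Let $O\supset\kk$ be a discrete valuation ring with uniformizer $P$. Let $A\in O[z]$ be monic of degree $d$, with discriminant $B\neq0$ and splitting field $L$. Extend the valuation to a valuation $v$ of $L$ with $v(P)=1$.
\begin{enumerate}
\item[(a)] If $\delta$ is a derivation of $O$ with $\delta P\in PO$, then $v(\delta y)\geq v(y)$ for all $y\in L$.
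\item[(b)] If $v(B)=1$, then $v(z_e)=\frac12$ for one edge $e$, all other root differences are units, and the transposition $e$ generates the inertia group.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $O'$ be the strict henselization of $O$, and let $\pi=P^{1/d!}$. Since $d!$ is invertible in $O$, the field $L$ embeds into the fraction field of $O'[\pi]$, compatibly with $v$. The derivation extends to $O'$, and $\delta\pi/\pi=\delta P/(d!\,P)$ lies in $O$. So $\delta$ preserves $O'[\pi]$. Every $y\neq0$ is a unit times a power of $\pi$, and (a) follows.

By Hensel's lemma, $A$ splits over $O'$ into factors that reduce to $(z-a)^m$, for distinct residues of $a\in O'$. The roots of such a factor satisfy $v(z_i-a)\geq1/m$, so it contributes at least $m-1$ to $v(B)$. If $v(B)=1$, then one factor is a ramified quadratic and the others are linear. This is (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
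We may assume that $n=\dim Z$ is positive. Let $F=\kk(Z)$. Let $A\in F[x,z]$ be the generic member, $L$ its splitting field over $F(x)$, and $G$ the Galois group. The $\kk$-derivations of $F$ form an $F$-vector space $T$ of dimension $n$. We let them kill $x$, so that each $\delta\in F[x]\otimes T$ is a derivation of $F[x]$. Its extension to $L$ commutes with $G$ and satisfies
\begin{equation}\label{eq:dz}
\delta z_i\,=\,-(\delta A)(z_i)/A_z(z_i).
\end{equation}
The coefficients of $A$ generate $F$. Hence $\partial\mapsto\partial A$ embeds $T$ into $F[x]^{d-1}$. The image generates a free $F[x]$-module of some rank $r\leq d-1$. Choose $\delta_1,\ldots,\delta_r\in F[x]\otimes T$ such that the $\delta_aA$ form a basis of this module. For a set $\Gamma$ of $r$ edges, we define
$$D_\Gamma\,=\,\det\Bigl(\frac{\delta_az_e}{z_e}\Bigr)_{1\leq a\leq r,\;e\in\Gamma}\qquad\text{and}\qquad N_\Gamma\,=\,\sqrt B\cdot D_\Gamma\cdot\prod_{e\in\Gamma}z_e .$$
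Note that $\sigma D_\Gamma=\pm D_{\sigma\Gamma}$ for $\sigma\in G$. We need three facts about these determinants.

First, {\em every spanning tree contains a set $\Gamma$ with $D_\Gamma\neq0$}. By (\ref{eq:dz}), the $r$ vectors $(\delta_az_1,\ldots,\delta_az_d)$ are linearly independent over $L$. They lie in the hyperplane of vectors with sum zero. The differences along a spanning tree are coordinates on that hyperplane.

Second, {\em $N_\Gamma$ is integral over $F[x]$}. Indeed, $\det(\delta_az_e)$ is an integer combination of the minors $\det(\delta_az_i)_{i\in I}$ with $|I|=r$. Write such a minor as a fraction using (\ref{eq:dz}). The numerator is divisible by the Vandermonde product $\Delta_I$ of the $z_i$ with $i\in I$. The denominator is $\pm\Delta_I^2\prod_{i\in I,\,j\notin I}(z_i-z_j)$. After one factor $\Delta_I$ is cancelled, it divides $\sqrt B$.

Third, we claim that
\begin{equation}\label{eq:key}
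n-r\,\leq\,-\deg D_\Gamma\qquad\text{whenever }D_\Gamma\neq0 .
\end{equation}
View $T$ as a space of sections of $\cO(m)^{d-1}$ on $\PP^1_F$, for large $m$. It generates a subsheaf $\mathcal E$, which is a globally generated vector bundle of rank $r$. Thus $n\leq h^0(\mathcal E)=\deg\mathcal E+r$. Choose $\partial_1,\ldots,\partial_r\in T$ that span the fiber of $\mathcal E$ at infinity. Their wedge product has all of its $\deg\mathcal E$ zeros on the affine line. Hence
$$\partial_1A\wedge\cdots\wedge\partial_rA\,=\,f\cdot\delta_1A\wedge\cdots\wedge\delta_rA,\qquad\text{where }f\in F[x]\text{ and }\deg f\geq n-r .$$
By (\ref{eq:dz}) we have $fD_\Gamma=\det(\partial_az_e/z_e)$. Lemma \ref{lem:local}(a), with $P=1/x$, shows that all entries of this matrix have degree at most zero. This proves (\ref{eq:key}).

We now distinguish three cases, which together cover all possibilities.

{\em Suppose that $r=d-1$.} Then $N_\Gamma$ is the same, up to sign, for all spanning trees $\Gamma$. Its square is invariant under $G$, so it is a nonzero polynomial. Thus $\deg N_\Gamma\geq0$. For the tree in Lemma \ref{lem:tree}, the inequality (\ref{eq:key}) gives
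\begin{equation}\label{eq:full}
n-(d-1)\,\leq\,\frac b2+\sum_{e\in\Gamma}\lambda_e\,\leq\,\gamma b-\frac hw .
\end{equation}

{\em Suppose that $G=\mathbb S_d$ and $r\leq d-2$.} Pick $\Gamma$ with $D_\Gamma\neq0$. The norm of $N_\Gamma$ is a nonzero polynomial, so the average of $\deg N_{\sigma\Gamma}$ over $\sigma\in G$ is nonnegative. The average of $\lambda_{\sigma e}$ is $b/w$. Averaging (\ref{eq:key}) gives $n-r\leq b/2+rb/w\leq\gamma b-b/w$.

{\em Suppose that $G\neq\mathbb S_d$.} The transpositions in $G$ form a disconnected graph, so its complement contains a spanning tree. Pick $\Gamma$ in that tree with $D_\Gamma\neq0$. We claim that $\sqrt B\,D_\Gamma$ is integral over $F[x]$. Let $v$ be a valuation of $L$ above a prime $P$ of $F[x]$, with $v(P)=1$. If $v(B)\leq1$, then the $z_e$ with $e\in\Gamma$ are units by Lemma \ref{lem:local}(b). Hence $v(\sqrt B\,D_\Gamma)=v(N_\Gamma)\geq0$.

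Now let $v(B)\geq2$. After a change of basis over $F[x]_{(P)}$, which multiplies $D_\Gamma$ by a unit, we have $\delta_aP=0$ for $a\geq2$. Lemma \ref{lem:local}(a) applies to $P\delta_1,\delta_2,\ldots,\delta_r$, and it gives $v(D_\Gamma)\geq-1$. This proves the claim.

So some conjugate of $\sqrt B\,D_\Gamma$ has nonnegative degree, and (\ref{eq:key}) yields $n-r\leq b/2$. This is the second assertion of the theorem. It implies (\ref{eq:dim}), because $b/2\leq\gamma b-b/w$.
\end{proof}

\begin{remark}
Take $A=z^3+Uz+V$ over $\mathbb C$, with $UV\neq0$ and $U^3/V^2$ not constant. Let $Z$ be its orbit under scalings and affine substitutions in $x$. Then $n=3$ and $r=2$, so (\ref{eq:full}) reads $b\geq\kappa+1$. We recover Davenport's inequality $\deg(4U^3+27V^2)\geq\frac12\deg U+1$ from \cite{Dav}. Example \ref{ex:birch} attains equality.
\end{remark}

\section{Recovery: Residues at Branch Points}\label{sec3}

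From now on we fix the constants
$$\eta\,=\,\frac1{800\,d^4}\qquad\text{and}\qquad\epsilon\,=\,\frac{\eta}{d^2}.$$
We have not tried to optimize them.

\begin{theorem}\label{thm:rec}
Let $b$ be large in terms of $d$. The Zariski closure of the set of discriminants of degree $b$ has dimension between $\gamma b-w$ and $\gamma b+d-1$. The polynomials of degree $b$ whose inverse problem has two inequivalent solutions lie in a variety of dimension at most $(\gamma-\epsilon)b$.
\end{theorem}

All solutions are allowed here, whatever their degree. Our first lemma reduces the problem to finitely many unknowns. Its proof uses the logarithmic derivative method of Mason \cite{Mas}. The simple root rules out the inseparable solutions that occur in positive characteristic.

\begin{lemma}\label{lem:height}
If $B$ has a simple root, then $\kappa\leq(d!+1)\,b$.
\end{lemma}

\begin{proof}
Set $u_e=B\,z_e'/z_e$, where the prime denotes $d/dx$. We apply Lemma \ref{lem:local}(a) to $(x-s)\,d/dx$ at each root $s$ of $B$, and to $x\,d/dx$ at infinity. At all other points, $z_e$ is a unit and $z_e'$ is regular. So $u_e$ is integral over $\kk[x]$, and all its conjugates have degree less than $b$. A nonzero difference $u_e-u_{e'}$ has a nonzero polynomial as its norm. Its degree therefore lies between $-(d!-1)b$ and $b$.

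At a simple root $s$ of $B$, the $z_i$ are power series in $(x-s)^{1/2}$. Label them so that $z_{12}$ is the difference that vanishes there. Then $u_{2j}$ vanishes at $s$ for $j\geq3$, while $u_{12}$ does not. Thus $u_{12}\neq u_{2j}$. Differentiating $z_{1j}=z_{12}+z_{2j}$ gives
$$z_{1j}\,(u_{1j}-u_{2j})\,=\,z_{12}\,(u_{12}-u_{2j}).$$
Hence $\lambda_{1j}\leq\lambda_{12}+d!\,b$, for every extension of $\deg$ to $L$. Since $\sqrt B/z_{12}$ is integral and nonzero, some extension has $\lambda_{12}\leq b/2$. Now use (\ref{eq:h}).
\end{proof}

The next lemma says that discriminants rarely have large square factors. The factorization in its proof is also used in \cite[Proposition 7]{BSW2}.

\begin{lemma}\label{lem:square}
Let $1\leq n\leq k$ be integers. The curves in $\cP_k$ whose discriminant is divisible by $f^2$, for some $f$ of degree $n$, form a set of codimension at least $n/d$.
\end{lemma}

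\begin{proof}
Write $f=\prod(x-s_i)^{m_i}$. Since $n\leq k$, reduction of $A_2,\ldots,A_d$ modulo $f^2$ is surjective. So the conditions at the points $s_i$ are independent. Let $c_i$ be the codimension of the condition that $B$ vanishes to order $2m_i$ at $s_i$. We have $c_i\geq2$, because the discriminant hypersurface is reduced.

For fixed $A_2,\ldots,A_{d-1}$, we can write $B=\pm d^d\prod_{j=1}^{d-1}(A_d-\tau_j)$ with $\tau_j$ algebraic over $\kk(x)$. One factor must vanish to order at least $2m_i/(d-1)$ at $s_i$. This determines that many Taylor coefficients of $A_d$, up to finitely many choices. Hence $c_i\geq2m_i/(d-1)$. When the $s_i$ are allowed to move, the codimension is still at least $\sum(c_i-1)\geq\sum c_i/2\geq n/d$.
\end{proof}

We come to the main step. Let $k$ be a positive integer. For $A\in\cP_k$ with $B\neq0$, let $S$ be the set of simple roots of $B$. We assume that
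\begin{equation}\label{eq:many}
|S|\,=\,wk-\ell,\qquad\text{where}\quad\ell+1\,\leq\,\frac k{100\,d}.
\end{equation}
Above $s\in S$ lies one ramification point $p_s=(s,\zeta_s)$. The derivatives $A_x$ and $A_{zz}$ are nonzero there. We give $x$ weight $1$ and $z$ weight $k$.

\begin{lemma}\label{lem:bezout}
Assume (\ref{eq:many}). Then $A$ is irreducible, and no scaling $t\neq1$ fixes $A$. If $R\in\kk[x,z]$ has weight at most $m$ and is not a multiple of $A$, then its orders of vanishing on the curve at the points $p_s$ add up to at most $dm$. In particular, no nonzero polynomial of weight at most $(d-\frac32)k$ vanishes at all $p_s$.
\end{lemma}

\begin{proof}
If $A$ factors, then $B$ is a square times the product of the discriminants of the two factors. That product has degree at most $(w-2)k$, which contradicts (\ref{eq:many}). The norm $\prod_iR(x,z_i)$ is therefore a nonzero polynomial of degree at most $dm$. This gives both statements on vanishing. A scaling $t\neq1$ that fixes $A$ also fixes each $\zeta_s$. Then $z$ would vanish at all $p_s$, which we have just excluded.
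\end{proof}

Let $W_k$ be the variety of triples $(A,\hat A,\rho)\in\cP_k\times\cP_k\times\kk$ with $\discr_z(\hat A)=\rho\cdot\discr_z(A)$.

\begin{proposition}\label{prop:rigid}
Let $(A,\hat A,\rho)\in W_k$, where $\rho\neq0$, the curve $A$ satisfies (\ref{eq:many}), and $\hat A$ is not equivalent to $A$. Then $W_k$ has dimension at most $\gamma b-k/25$ at this point.
\end{proposition}

\begin{proof}
First let $d=3$, and write $A=z^3+Uz+V$. The equation of $W_k$ is
$$27\,(\hat V-\sqrt\rho\,V)(\hat V+\sqrt\rho\,V)\,=\,4\,(\rho U^3-\hat U^3).$$
If both sides vanish, then the two curves are equivalent. So both sides are nonzero near our point. There, $(U,\hat U,\rho)$ determines the two factors on the left up to one scalar and finitely many choices. The dimension is at most $4k+4$. This suffices, as $\gamma b\geq5k-\ell$.

Now let $d\geq4$. We bound the Zariski tangent space of $W_k$. Objects attached to $\hat A$ carry a hat. The set $S$ is the same for both curves.

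\smallskip\noindent{\em Step 1: linear relations among velocities.}
A tangent vector $\dot A$ to $\cP_k$ is a polynomial of weight at most $dk$ and of degree at most $d-2$ in $z$. It moves the branch point $s\in S$ with velocity $\dot s=-\dot A(p_s)/A_x(p_s)$. Write $B=B_0\prod_{s\in S}(x-s)$, and consider the function $g=B_0/A_z^2$ on the curve. We have
$$g(z_i)\,=\,\frac{\discr_z\bigl(A/(z-z_i)\bigr)}{\prod_{s\in S}(x-s)} .$$
So $g(z_i)$ is integral away from $S$, and its degree is at most $\ell-2(d-1)k$. Near $p_s$, the leading term of $A_z^2$ on the curve is $-2A_x(p_s)A_{zz}(p_s)(x-s)$. Hence, for any $R\in\kk[x,z]$, the trace $\Tr(gR\dot A)\in\kk(x)$ has at most simple poles on the affine line, all in $S$. The residue at $s$ is
\begin{equation}\label{eq:res}
\omega_s\,R(p_s)\,\dot s,\qquad\text{where}\quad\omega_s=B_0(s)/A_{zz}(p_s)\neq0 .
\end{equation}
Let $\cQ$ be the space of polynomials of weight at most $m=(d-2)k-\ell-2$. For $R\in\cQ$ the trace has degree at most $-2$, so the residues (\ref{eq:res}) sum to zero. Thus the velocity vector is orthogonal to
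$$Q\,=\,\bigl\{\,(\omega_sR(p_s))_{s\in S}\,:\,R\in\cQ\,\bigr\}\,\subset\,\kk^S .$$
By Lemma \ref{lem:bezout}, we have $\dim Q=\dim\cQ=\binom{d-1}2k-(d-2)(\ell+1)$.

\smallskip\noindent{\em Step 2: tangent vectors with zero velocity.}
Suppose that $\dot s=0$ for all $s\in S$. Consider
$$H(y)\,=\,\sum_{i=1}^dg(z_i)\,\dot A(z_i)\,\frac{A(y)}{y-z_i}.$$
The coefficient of $y^j$ has the form $\Tr(gR\dot A)$, with $R$ of weight at most $(d-1-j)k$. By (\ref{eq:res}) it is a polynomial in $x$. Its degree is at most $\ell+(1-j)k$. Hence $H=H_0+H_1y$ with $\deg H_1\leq\ell$. The values $H(z_i)=B_0\dot A(z_i)/A_z(z_i)$ sum to zero, because $\deg_z\dot A\leq d-2$. So $H_0=0$. Since $H$ determines $\dot A$, these tangent vectors form a space of dimension at most $\ell+1$.

\smallskip\noindent{\em Step 3: the tangent space.}
For a tangent vector $(\dot A,\dot{\hat A},\dot\rho)$ to $W_k$, the two curves give the same velocity vector, and $\dot\rho$ is determined by the other entries. Let $c$ be the codimension of $Q\cap\hat Q$ in $Q$. By Steps 1 and 2, the tangent space has dimension at most
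$$2(\ell+1)+|S|-\dim Q-c\;=\;\gamma wk-\ell+d(\ell+1)-c\;\leq\;\gamma b+\frac k{100}-c .$$
We are done if $c>k/20$. We assume $c\leq k/20$, and we show that the curves are equivalent.

\smallskip\noindent{\em Step 4: comparing the ramification points.}
There is a subspace $\cQ_0\subset\cQ$ of codimension $c$, and an injective linear map $\phi:\cQ_0\to\cQ$, such that
\begin{equation}\label{eq:phi}
\omega_s\,R(p_s)\,=\,\hat\omega_s\,\phi(R)(\hat p_s)\qquad\text{for all }R\in\cQ_0\text{ and }s\in S .
\end{equation}
Fix $j\in\{0,1\}$ and put $n=m-jk$. Since $d\geq4$, we have $n>c$. The space $\mathcal U=\{u\in\kk[x]:uz^j\in\cQ_0\}$ has codimension at most $c$ among the polynomials of degree at most $n$. The kernel of $\mathcal U\otimes\cO\to\cO(n)$ on $\PP^1$ is a sum of at least $n-c$ line bundles $\cO(-a_i)$, where $a_i\geq1$ and $\sum a_i\leq n$. Thus $a_i\leq c+1$. This means that the $\kk[x]$-linear relations $\sum g_iv_i=0$ among elements $v_i\in\mathcal U$ are generated by those with $\deg g_i\leq c+1$.

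For such a relation, $\sum g_i\,\phi(v_iz^j)$ vanishes at all $\hat p_s$, by (\ref{eq:phi}). Its weight is at most $m+c+1$, so it is zero by Lemma \ref{lem:bezout}. Hence $\phi$ respects all relations. In particular,
$$v\,\phi(uz^j)\,=\,u\,\phi(vz^j)\qquad\text{for all }u,v\in\mathcal U .$$
The space $\mathcal U$ contains some $u_j\neq0$ of degree at most $c$, and some $v$ of degree at least $n-c$. Comparing weights, we find that $\phi(u_jz^j)$ has weight at most $jk+2c$. Since $2c<k$, we can write $\phi(u_0)=f_0\neq0$ and $\phi(u_1z)=f_1z+f_2$, with $f_0,f_1,f_2\in\kk[x]$. We substitute both into (\ref{eq:phi}) and eliminate $\omega_s/\hat\omega_s$. The result is
\begin{equation}\label{eq:lin}
\alpha(s)\,\zeta_s\,=\,\beta_1(s)\,\hat\zeta_s+\beta_0(s)\qquad\text{for all }s\in S .
\end{equation}
Here $\alpha=f_0u_1\neq0$ and $\beta_1=u_0f_1$ have degree at most $3c$, and $\beta_0=u_0f_2$ has degree at most $k+3c$.

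\smallskip\noindent{\em Step 5: comparing the curves.}
The polynomial $R=\alpha^dA\bigl(x,(\beta_1z+\beta_0)/\alpha\bigr)$ has weight at most $d(k+3c)$. By (\ref{eq:lin}), both $R$ and $R_z$ vanish at each $\hat p_s$. The curve $\hat A$ has a vertical tangent there, so $R$ vanishes on it to order at least two. Since $d\geq4$, we have $d^2(k+3c)<2|S|$. Lemma \ref{lem:bezout} implies that $\hat A$ divides $R$. As $A$ is irreducible, its roots are the $d$ elements $(\beta_1\hat z_i+\beta_0)/\alpha$. They sum to zero, so $\beta_0=0$. Comparing discriminants gives $\rho\,(\beta_1/\alpha)^w=1$. Hence $\beta_1/\alpha$ is a constant, and the curves are equivalent.
\end{proof}

For use in Section \ref{sec4}, we keep track of degrees as well as dimensions. The degree of a variety is the sum of the degrees of its components. We recall three facts from \cite{Hei}. Polynomials of degree at most $D$ in $N$ variables define a variety of degree at most $D^N$. The degree of an intersection is at most the product of the degrees. Linear projections do not increase the degree.

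We call a set, depending on $b$, {\em small} if for large $b$ it lies in a variety of dimension at most $(\gamma-\epsilon)b$ and degree at most $C^b$, where $C$ depends only on $d$. A curve with $\deg B=b$ is {\em typical} if $h\leq\eta b$ and $B$ has no factor $f^2$ with $\deg f>2d\eta b$.

\begin{proposition}\label{prop:small}
For large $b$, typical curves are irreducible and are fixed by no scaling $t\neq1$. Among the curves with $\deg B=b$, the following sets are small:
\begin{enumerate}
\item[(a)] curves with $h>\eta b$ whose discriminant has a simple root;
\item[(b)] curves with $h\leq\eta b$ that are not typical;
\item[(c)] typical curves whose discriminant is proportional to that of an inequivalent typical curve.
\end{enumerate}
Call a polynomial of degree $b$ {\em exceptional} if it has no simple root, or if it is the discriminant of a curve in (a), (b) or (c). The set of exceptional polynomials is also small.
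\end{proposition}

\begin{proof}
By Lemma \ref{lem:height}, the height $\kappa$ in (a) is $O(b)$, and it takes $O(b)$ values. A curve in (a) lies on a component $Z$ of the variety $\{A\in\cP_\kappa:\deg\discr_z(A)\leq b\}$. By semicontinuity, the general member of $Z$ has the same $\kappa$ and $b$. Theorem \ref{thm:dim} gives $\dim Z\leq\gamma b+d-1-\eta b/w$, and we have $\eta/w>\epsilon$.

The curves in (b) and (c) lie in $\cP_k$ for $k=\lceil(1+\eta)b/w\rceil$. This space has dimension at most $\gamma b+\eta b+O(1)$. Lemma \ref{lem:square}, with $n=\lfloor2d\eta b\rfloor+1$, shows that (b) has codimension at least $2\eta b$ in it.

The multiple roots of a typical discriminant have total multiplicity at most $6d\eta b$. So, for large $b$,
$$\ell+1\,\leq\,\eta b+w+6d\eta b+1\,\leq\,7d\eta b\,\leq\,\frac k{100\,d}.$$
This is (\ref{eq:many}). The first assertion now follows from Lemma \ref{lem:bezout}. Proposition \ref{prop:rigid} bounds the dimension of (c) by $\gamma b-k/25$.

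Polynomials without a simple root have the form $f^2g^3$, and they form a set of dimension at most $b/2+1$.

It remains to bound the degrees. Each set above lies in a union of $O(b)$ projections of varieties, or of some of their components. These varieties are defined by equations of degree at most $2d$ in $O(b)$ variables. For (b), use the triples $(A,f,g)$ with $f$ monic of degree $n$ and $\discr_z(A)=f^2g$. To pass from curves to discriminants, use the graph of $\discr_z$. So all degrees are at most $C^b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rec}]
The exceptional polynomials form a cone. If $B$ is not exceptional, then all solutions of its inverse problem are typical, and they are equivalent to each other. This proves the second assertion. The upper bound in the first assertion follows from Theorem \ref{thm:dim} and Lemma \ref{lem:height}, since polynomials without a simple root contribute dimension at most $b/2+1$.

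For the lower bound, let $k=\lceil b/w\rceil$ and $j=wk-b$. There is a curve in $\cP_k$ with $\deg B=b$. This is clear for $j=0$. For $j>0$, take $A_i=a_ix^{ik}+a_i'x^{ik-j}$, where $a$ is a smooth point of the discriminant hypersurface and $a'$ is a transverse vector. The condition $\deg B\leq b$ consists of $j<w$ equations on $\cP_k$. So our curve lies on a component of dimension at least $\gamma b-w$. By Proposition \ref{prop:small}, a general member of this component is typical and not in (c). Hence $\discr_z$ is generically finite on it.
\end{proof}

\section{Finite Fields: Counting Monogenic Extensions}\label{sec4}

Let $\FF_q$ have characteristic larger than $d$. We normalize the Haar measure on $K_\infty=\FF_q((1/x))$ so that the elements of negative degree have measure one. Let $\vol(b)$ be the measure of the region
$$\bigl\{\,(A_2,\ldots,A_d)\in K_\infty^{d-1}\,:\,\deg\discr_z(A)=b\,\bigr\}.$$
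An extension of $\FF_q(x)$ is {\em monogenic} if the integral closure of $\FF_q[x]$ in it is generated by one element over $\FF_q[x]$. Its discriminant is the discriminant of that ring over $\FF_q[x]$. We count extensions up to isomorphism over $\FF_q(x)$. Implied constants in this section depend on $d$ and $q$.

\begin{theorem}\label{thm:count}
For each $d\geq3$ there is a constant $q_0$ such that the following holds for every $q\geq q_0$ prime to $d!$. The function $\theta(b)=\vol(b)/q^{\gamma b}$ is finite, positive, and periodic modulo $w$. Put $E=q^{(\gamma-\epsilon/2)b}$.
\begin{enumerate}
\item[(i)] The number of monic $B\in\FF_q[x]$ of degree $b$ whose inverse problem has a solution over $\FF_q$ is $\,\vol(b)/(q-1)+O(E)$. For all but $O(E)$ of them, the solution is unique up to equivalence.
\item[(ii)] The number of monogenic extensions of $\FF_q(x)$ of degree $d$, with discriminant of degree $b$, is $\,\vol(b)/q+O(E)$.
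\end{enumerate}
\end{theorem}

Landesman and Levy \cite[Section 1.1]{LL} prove that, for large $q$ prime to $d!$, there are $\gg X$ extensions of $\FF_q(x)$ of degree $d$ with group $\mathbb S_d$ and with discriminant of norm $q^b\leq X$. Part (ii) shows that only $O(X^\gamma)$ are monogenic.

\begin{corollary}
Let $d\geq3$, and let $q$ be large and prime to $d!$. When the covers of degree $d$ of the affine line over $\FF_q$ are ordered by their number of branch points, the projections of smooth plane curves have density zero.
\end{corollary}

\begin{example}[$d=3$, $b=6k$]
Here $B=-4U^3-27V^2$. Curves of height $k$ contribute $(q^2-q)q^{5k}$ to the volume. Every other curve has height $k+j$ for an integer $j\geq1$, and the leading coefficients of $(U,V)$ form one of the $q-1$ smooth points on the cuspidal cubic. The defect equals $6j$ with probability $(q-1)q^{-6j}$. Therefore
$$\vol(6k)\,=\,(q^2-q)\,q^{5k}+\sum_{j\geq1}(q-1)^2\,q^{5(k+j)-6j}\,=\,(q^2-1)\,q^{5k}.$$
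Asymptotically, $(q+1)q^{5k}$ monic polynomials of degree $6k$ are proportional to some $4U^3+27V^2$. A proportion $1/(q+1)$ of them has no solution with $\deg U\leq2k$ and $\deg V\leq3k$.
\hfill$\diamond$
\end{example}

Height and defect make sense for curves over $K_\infty$, and Lemma \ref{lem:tree} holds for them with the same proof. It now bounds a volume.

\begin{lemma}\label{lem:vol}
The function $\theta$ is finite, positive and periodic modulo $w$. The curves with $h>\eta b$ contribute $O(q^{(\gamma-\epsilon)b})$ to $\vol(b)$.
\end{lemma}

\begin{proof}
The substitution $A_i\mapsto x^iA_i$ gives $\vol(b+w)=q^{\gamma w}\vol(b)$. Near a smooth point of its zero set, the discriminant takes every sufficiently negative degree on an open set. So $\theta$ is periodic and positive.

There are finitely many \'etale algebras of degree $d$ over $K_\infty$, since all are tame. Each curve with $B\neq0$ is the characteristic polynomial of an element of trace zero in one of them. The map from elements to characteristic polynomials has Jacobian $\sqrt B$, up to a constant. The $z_e$ along a spanning tree are independent linear forms on the space of such elements. Hence, by Lemma \ref{lem:tree}, the curves with a given vector $(\lambda_e)$ have measure
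$$O\bigl(q^{b/2}\cdot q^{b/d-h/w}\bigr)\,=\,O\bigl(q^{\gamma b-h/w}\bigr).$$
The numbers $h$ and $\lambda_e$ lie in $\frac1{d!}\mathbb Z$, and $\kappa-h\leq\lambda_e\leq\kappa$. So $O((h+1)^{d^2})$ vectors occur for given $b$ and $h$. Summing over $h$ proves finiteness. Summing over $h>\eta b$ proves the last claim.
\end{proof}

The following density is due to Lenstra in the case of $\mathbb Z_p$; see \cite[Proposition 3.5]{ABZ}. We include a short proof.

\begin{lemma}\label{lem:lenstra}
Let $P\in\FF_q[x]$ be a prime, with norm $|P|=q^{\deg P}$. Whether a curve has a singular point above $P$ depends only on $A$ modulo $P^2$. This happens for a proportion $|P|^{-2}$ of the residue classes.
\end{lemma}

\begin{proof}
By translating $z$, we may count all monic polynomials of degree $d$. A singular point is a maximal ideal $(P,g)$ with $A\in(P,g)^2$. Let $g$ be monic of degree $j$ in $z$ and squarefree modulo $P$. Then $A\in(P,g)^2$ has probability $|P|^{-3j}$ if $2j\leq d$, and probability zero otherwise. The sum of the M\"obius function $\mu(g)$ over monic $g$ of degree $j$ modulo $P$ is $1$ for $j=0$, is $-|P|$ for $j=1$, and is zero for $j\geq2$. By inclusion-exclusion, the probability of having no singular point is $1-|P|^{-2}$.
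\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
We may assume that $b$ is large. We apply Proposition \ref{prop:small} over $\overline{\FF}_q$. An affine variety of dimension $n$ and degree $D$ has at most $Dq^n$ points with coordinates in $\FF_q$; see \cite[Lemma 2.1]{CM}. Take $q_0=(d!\,C)^{2/\epsilon}$. Then each of the small sets has at most $E/(d!)^b$ such points.

Let $\Omega\subset K_\infty^{d-1}$ be the region where $\deg B=b$ and $h\leq\eta b$. Its measure is $|\Omega|=\vol(b)+O(E)$, by Lemma \ref{lem:vol}. Put $t=\lfloor b/w\rfloor$. On $\Omega$ we have $t\leq\kappa$ and $h\leq\kappa$. Changing the $A_i$ by terms of degree less than $t$ preserves $\kappa$, and it changes $B$ by terms of degree less than $(w-1)\kappa\leq b$. So $\Omega$ is a union of cosets of the group $\{\deg<t\}^{d-1}$. Each coset has measure $q^{t(d-1)}$ and contains that many points of $\FF_q[x]^{d-1}$. Thus $\Omega$ contains exactly $|\Omega|$ curves over $\FF_q$, and they are equidistributed modulo $f^2$ whenever $2\deg f\leq t$.

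We next count the smooth curves in $\Omega$. Smoothness is detected by the sum $\sum\mu(f)$, over all monic squarefree $f$ such that the curve is singular above each prime factor of $f$. Such an $f$ satisfies $f^2\mid B$. We truncate the sum at $\deg f\leq2d\eta b$, which is at most $t/2$. This affects only the curves in Proposition \ref{prop:small}(b), each by at most $2^b$. By Lemma \ref{lem:lenstra}, the number of smooth curves in $\Omega$ is
\begin{equation}\label{eq:smooth}
|\Omega|\sum_{\deg f\leq2d\eta b}\mu(f)\,q^{-2\deg f}\,+\,O(E)\;=\;\Bigl(1-\frac1q\Bigr)\vol(b)+O(E).
\end{equation}

Suppose that two typical curves over $\FF_q$ are equivalent over $\overline{\FF}_q$. The scaling between them is unique, so it lies in $\FF_q^*$. Hence each equivalence class of typical curves over $\FF_q$ has exactly $q-1$ members. This has two consequences.

First, only $O(E)$ curves in $\Omega$ have an exceptional discriminant. Indeed, once the small sets (b) and (c) are removed, at most $q-1$ curves remain for each exceptional monic polynomial. Second, a monic $B$ that is not exceptional has either no solution over $\FF_q$ or exactly $q-1$ solutions. These are equivalent and they lie in $\Omega$. So $|\Omega|/(q-1)+O(E)$ such $B$ are solvable. There are $O(E)$ exceptional polynomials, and (i) follows.

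The ring of integers of a monogenic extension is $\FF_q[x,z]/(A)$ for a smooth irreducible curve $A$ with the same discriminant, and conversely. Typical curves are irreducible. So the monogenic extensions whose discriminant is not exceptional correspond bijectively to the equivalence classes of smooth curves in $\Omega$ whose discriminant is not exceptional. By (\ref{eq:smooth}), their number is $\vol(b)/q+O(E)$.

Finally, fix an exceptional $B$. An extension of degree $d$ with this discriminant is tame, and it is unramified outside infinity and the roots of $B$. The geometric tame fundamental group of the complement of these points is topologically generated by at most $b$ elements \cite[XIII, Corollaire 2.12]{SGA}. Frobenius adds one generator. So there are at most $(d!)^{b+1}$ such extensions. All exceptional $B$ together contribute $O(E)$, and (ii) follows.
\end{proof}

\end{document}
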